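\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{openproblem}{Open problem}
\newtheorem*{theorem-nonumber}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Tg}{\mathcal{T}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{Boundary area and ergodicity of dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that dispersing billiards with disjoint scatterers on a torus are ergodic in every dimension, with no assumption of algebraicity, low complexity or finite horizon.
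\end{abstract}
\maketitle

\section{Introduction}

\noindent In 1970 Ya.~G. Sinai \cite{SINAI} proved that the billiard outside strictly convex scatterers on the $2$-torus is ergodic. In 1987 he and N.~Chernov \cite{SC} extended the theory to higher dimensions, see also \cite{KSS}. Fifteen years later P.~B\'alint, N.~Chernov, D.~Sz\'asz and I.~P. T\'oth \cite{BCST02} discovered that in dimension at least three the singularity sets of the iterated billiard map lack the regularity on which these proofs rely. They repaired the argument for algebraic scatterers. The ergodicity of the billiard with general smooth scatterers was left open, see the survey \cite{SZASZ}.

Here we settle this problem. The class of billiards is the following.

\begin{definition}
Let $d\geq2$ and let $\Lambda\subseteq\R^d$ be a lattice. Consider a nonempty, locally finite, $\Lambda$-invariant family of pairwise disjoint compact convex bodies in $\R^d$, the \emph{scatterers}. Assume that their boundaries are of class $C^{2,\alpha}$ for some $\alpha>0$ and have positive definite second fundamental form. The billiard in their complement, taken modulo $\Lambda$, is a \emph{dispersing billiard}.
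\end{definition}

\begin{theorem}\label{thm:K}
The billiard map of every dispersing billiard is a $K$-automorphism with respect to the Liouville measure. In particular it is mixing, and the billiard flow is ergodic.
\end{theorem}

Note that the horizon may be infinite, i.e.\ the time between two collisions need not be bounded. Some condition beyond convexity is necessary, as parallel cubes show.

Theorem~\ref{thm:K} follows from a rigidity result for sets that can be recognized both from the past and from the future. To state it we fix a model of the phase space.

\begin{definition}
A \emph{flight} is an oriented segment that joins two scatterers, is transverse to their boundaries, and meets scatterers only at its endpoints. Its \emph{type} is the ordered pair of these scatterers, modulo $\Lambda$. Let $\M$ be the manifold of flights modulo $\Lambda$, let $\mu$ be its Liouville measure, and let $T$ be the billiard map, which takes a flight to the next one. A measurable set $A\subseteq\M$ is \emph{determined by the past} if, up to a null set, it belongs to the $\sigma$-algebra generated by the types of $T^{-k}x$, $k\geq0$. Sets \emph{determined by the future} are defined in the same way with $T^kx$.
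\end{definition}

\begin{theorem}\label{thm:rigid}
If $A\subseteq\M$ is determined by the past and by the future, then every flight has a neighborhood on which the indicator function of $A$ is almost everywhere constant.
\end{theorem}

For $d\geq3$ the strongest earlier results known to us are the following.

\begin{theorem-nonumber}[B\'alint, Chernov, Sz\'asz, T\'oth \cite{BCST02}]
A dispersing billiard whose scatterers have algebraic boundaries is ergodic.
\end{theorem-nonumber}

\begin{theorem-nonumber}[Bachurin, B\'alint, T\'oth \cite{BBT}, see also \cite{BT08}]
A dispersing billiard with smooth scatterers and finite horizon is ergodic if the complexity of its singularities grows subexponentially.
\end{theorem-nonumber}

The second result cannot cover all billiards with finite horizon, since the complexity can grow exponentially \cite{BT12}. In both results the additional hypothesis serves to control the geometry of the singularities of $T^n$.

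Our strategy has a parallel in the work of V.~Bangert and P.~Emmerich \cite{BE} on surfaces without conjugate points. They apply E.~Hopf's method \cite{HOPF48}, which combines the Riccati equation with the invariance of the Liouville measure, to an exhaustion. They avoid hypotheses on the geometry of the boundaries by using one integrated estimate twice. The first use shows that a certain quantity is finite. The second concerns only the tail of the exhaustion, where the boundary term becomes negligible. We also use one estimate twice, although the estimate itself is a different one. Our boundary terms come from tangential collisions. The first use of the estimate shows that the boundary of $A$ has finite area, so that it has a tangent plane almost everywhere. The second shows that the Jacobi field dual to this plane grows in forward time. By symmetry it also grows in backward time, and so the boundary has area zero. We never need to know how the singularity sets fit together.

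Several ingredients are classical. The comparison of past and future goes back to Hopf \cite{HOPF39}. The wave fronts and the counting of returns in Section~6 are due to Sinai and Chernov \cite{SC}, and Lemma~\ref{lem:boundary} is a version of their tail bound. The monotone quadratic form on Jacobi fields is central in \cite{LW}, and Chernov and Sim\'anyi \cite{CS} applied it to the normals of smooth invariant hypersurfaces. The new step is to produce and then exclude such a hypersurface by means of sets of finite perimeter.

The proof uses the positive distance between the scatterers. It does not answer the following question.

\begin{openproblem}
Does Theorem~\ref{thm:K} hold on each component of the table if the scatterers are allowed to intersect transversally?
\end{openproblem}

\textbf{Plan of the paper.} Section~2 collects facts on Jacobi fields and tangent lines. The exhaustion is constructed in Section~3, and in Section~4 we compare past and future on it. Theorem~\ref{thm:rigid} is proved in Section~5. The proof rests on an estimate for the boundary terms, which we establish in Section~6. In Section~7 we deduce Theorem~\ref{thm:K}.

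\section{Jacobi fields and the Riccati equation}

\noindent Put $m=d-1$. Let $\tau_0>0$ be the least distance between two scatterers, $D$ their largest diameter, and $\kappa>0$ their least principal curvature. We write $\nn$ for the outer unit normal of a scatterer and $S=d\nn$ for its shape operator, extended by $S\nn=0$. The closed $r$-neighborhood of a set $Z$ is denoted by $Z^r$.

The oriented lines of $\R^d$ form a manifold of dimension $2m$. A tangent vector at a line with direction $v$ is a Jacobi field, i.e.\ an affine map $J$ from the line to $v^\perp$. The form
\[
\omega(J_1,J_2)=\ip{J_1'}{J_2}-\ip{J_1}{J_2'}
\]
is symplectic. Locally $\M$ is an open set of lines, and $\mu$ is the symplectic volume. In terms of the initial point $q$ and the direction $v$ of a flight we have $d\mu=\cos\varphi\,dq\,dv$, where $\cos\varphi=\ip v\nn$. Thus $\mu$ is finite and $1/\cos\varphi$ is integrable. The length $\tau$ of a flight is integrable by Santal\'o's formula.

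A ray that leaves a scatterer transversally meets another one, since linear flows on the torus are recurrent. Hence it determines a flight unless its first contact is tangential. The map $T$ is a symplectic $C^1$-diffeomorphism between open subsets of $\M$. Its differential continues a Jacobi field through a collision by the rule
\begin{equation}\label{eqn:collision}
J_+=RJ_-,\qquad J_+'=RJ_-'+\Theta J_+,\qquad \Theta=2\cos\varphi\;\Pi^{t}S\,\Pi .
\end{equation}
Here $R$ is the reflection in $\nn^\perp$, $v$ is the outgoing direction, and $\Pi w=w-\ip w\nn v/\cos\varphi$. The collision point moves with velocity $\Pi J_+$. These formulas follow by differentiating the law of reflection, see \cite{SC}, \cite{BCST03}. We have $\Theta\geq2\kappa\cos\varphi$ on $v^\perp$. In particular, $\ip J{J'}$ is non-decreasing along every trajectory.

Consider an $m$-dimensional space of Jacobi fields given at some time by $J'=BJ$, with $B$ symmetric and nonnegative on $v^\perp$. We put $Bv=0$. Along a flight $B$ solves the Riccati equation $B'+B^2=0$, so that after time $t$ it equals
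\[
\Phi(B,t)=B(I+tB)^{-1}.
\]
At a collision it jumps to $RBR+\Theta$. We call such a $B$ a \emph{nonnegative solution}.

\begin{lemma}\label{lem:riccati}
Nonnegative solutions and their Jacobi fields have the following properties.
\begin{itemize}
\item[(a)] $|J|$ is non-decreasing, and $B\leq1/t$ after a time $t$ without collisions.
\item[(b)] If $B\geq c$ on $v^\perp$ at some moment, then a time $t$ later $B\geq c/(1+ct)$ on $v^\perp$, and $|J|$ has grown at least by the factor $1+ct$.
\item[(c)] Two nonnegative solutions along a trajectory of length $t$ differ at its end by at most $1/t$ in norm.
\end{itemize}
\end{lemma}

\begin{proof}
Both $\Phi(\cdot,t)=t^{-1}(I-(I+t\,\cdot)^{-1})$ and the jumps preserve the order of symmetric operators. Together with $\Theta\geq0$ and $\ip J{J'}=\ip J{BJ}$ this gives (a) and (b). For (c), let $B_0$ be the solution with initial value $0$. Then $E=B-B_0$ is nonnegative and satisfies $E'=-B_0E-EB_0-E^2$ along flights. Its largest eigenvalue $u$ is unchanged by collisions and satisfies $u'\leq-u^2$ almost everywhere. Hence every nonnegative solution ends between $B_0$ and $B_0+1/t$.
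\end{proof}

Every hyperplane of Jacobi fields is the kernel of $\omega(b,\cdot)$ for some $b\neq0$, unique up to a factor. We call $b$ a \emph{characteristic field} of the hyperplane. The sign of $\ip b{b'}$ does not depend on the factor.

Let $\Tg$ be the set of unit vectors $(q,v)$ tangent to the boundaries of the scatterers, modulo $\Lambda$. It is a compact $C^1$-manifold of dimension $2m-1$. Let $\nu$ be its volume measure.

\begin{lemma}\label{lem:tangent}
\begin{itemize}
\item[(a)] The lines tangent to a scatterer form a $C^1$-hypersurface. At the line given by $(q,v)\in\Tg$, a characteristic field is given by $b(q)=0$, $b'=\nn(q)$.
\item[(b)] For $\nu$-almost every $(q,v)$, the line is tangent to no second scatterer, and both half-lines from $q$ meet the interior of a scatterer.
\item[(c)] The flights for which some negative iterate is undefined lie in countably many $C^1$-hypersurfaces of $\M$, whose characteristic fields satisfy $\ip b{b'}>0$ along the flight.
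\end{itemize}
\end{lemma}

\begin{proof}
(a) For a fixed scatterer the map from $(q,v)$ to the line is injective. A vector in the kernel of its differential has $\dot v=0$ and $\dot q=cv$. Differentiating $\ip v\nn=0$ gives $c\ip v{Sv}=0$, so the map is an embedding. Its differential takes values in the hyperplane $\ip{J(q)}{\nn(q)}=0$.

(b) Nonzero affine fields that vanish at different points are linearly independent. So two hypersurfaces as in (a) intersect transversally. A half-line is dense in the torus unless $v$ lies in one of countably many hyperplanes. This is a $\nu$-null condition, because the Gauss map of a scatterer is a diffeomorphism and hence $(q,v)\mapsto v$ is a submersion.

(c) If $T^{-(k-1)}x$ is defined and $T^{-k}x$ is not, then the line arriving at the initial point of $T^{-(k-1)}x$ is tangent to a scatterer at an earlier point. This line depends on $x$ through a symplectic local diffeomorphism. We pull back the hypersurface from (a). The function $\ip b{b'}$ is positive just after the tangency, and stays positive.
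\end{proof}

In particular, by (c) and time reversal, all iterates of $T$ are defined almost everywhere.

\section{Construction of the exhaustion}

\noindent Fix a flight $x_0$, and let $H\cong\R^m$ be the hyperplane orthogonal to it through its midpoint. A nearby flight has coordinates $(a,p)$, where $a$ is its intersection with $H$ and $p$ is the projection of its direction to $H$. These coordinates are symplectic, $\mu$ is the Lebesgue measure, and a tangent vector $(\dot a,\dot p)$ satisfies $\ip J{J'}=\ip{\dot a}{\dot p}$ at the point $a$. Let $V$ be a small open coordinate ball about $x_0$, with compact closure in the chart. Let $U$ be the concentric ball of half the radius. Unless stated otherwise, constants $C$ depend only on the billiard and on $V$.

For $n\geq1$ and $x\in V\cap\dom T^{-n}$, let $h_n^-(x)\in S^{m}$ be the direction of $T^{-n}x$. The map $h_n^-$ is a $C^1$-submersion. The kernel of its differential is given by the nonnegative solution $B$ that vanishes on $T^{-n}x$. In coordinates it is the graph $\dot p=\Gamma_n^-(x)\dot a$, where $\Gamma_n^-(x)$ is the restriction to $H$ of the quadratic form $B$ at the point $a$. Reversing time, we define $h_n^+$ and $\Gamma_n^+$ from $T^n$. By Lemma~\ref{lem:riccati} there is $\lambda\in(0,1)$ such that, for all $n$,
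\begin{equation}\label{eqn:slopes}
\lambda\leq\Gamma_n^-\leq\lambda^{-1},\qquad \lambda\leq-\Gamma_n^+\leq\lambda^{-1},
\end{equation}
and moreover
\begin{equation}\label{eqn:cauchy}
\|\Gamma_n^--\Gamma_N^-\|\leq\frac1{N\tau_0}\qquad(n\geq N).
\end{equation}
Note that $(a,h_n^-)$ is a local diffeomorphism.

An \emph{$n$-path of size $r$} is a $C^1$-path $x_s$, $0\leq s\leq1$, in $V\cap\dom T^{-n}$ along which $h_n^-$ is constant and $da/ds$ is a constant vector of length at most $r$. It is determined by its initial point and this vector. For $x\in U\cap\dom T^{-n}$ let $W_n^-(x,r)$ be the set of endpoints of the $n$-paths of size $r$ that start at $x$.

\begin{definition}
Let $G^-(r)$ be the set of those $x\in U$ for which all negative iterates are defined and, for every $k\geq1$, the closure of $\bigcup_{n\geq k}W_n^-(x,r)$ is contained in $\dom T^{-k}$. The sets $W_n^+(x,r)$ and $G^+(r)$ are defined by reversing time.
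\end{definition}

We always take $r$ so small that these closures lie in $V$ and that Lemma~\ref{lem:contraction} below applies. An $n$-path persists and varies continuously under small changes of its data. So it suffices to test rational vectors $da/ds$, and $G^\pm(r)$ are Borel sets. They increase as $r$ decreases, and by Lemma~\ref{lem:boundary} they exhaust $U$ up to a null set.

If $x\in G^-(r)$, then every segment of length at most $r$ from $a(x)$ lifts to an $n$-path. Indeed, a partial lift is Lipschitz by \eqref{eqn:slopes}, its limit point lies in $\dom T^{-n}$, and there it can be continued. Hence $W_n^-(x,r)$ is the graph of a $C^1$-map $P^-$ on the closed ball of radius $r$ about $a(x)$, and $dP^-=\Gamma_n^-$. We call it a \emph{past leaf}. \emph{Future leaves} are defined in the same way.

\begin{lemma}\label{lem:meet}
A past leaf and a future leaf meet in at most one point. They do meet if the corresponding maps $P^-$ and $P^+$ are both defined on the closed ball of radius $s$ about some $a$, and $|P^-(a)-P^+(a)|<2\lambda s$.
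\end{lemma}

\begin{proof}
By \eqref{eqn:slopes} the map $F=P^--P^+$ satisfies $dF\geq2\lambda$ on its convex domain, so it is injective. Under the hypothesis it points outward on the boundary of the ball. Hence it has a zero.
\end{proof}

For $k\geq1$ let $\sigma_k(x)$ be the number of $j$ with $1\leq j<k$ and $T^{-j}x\in U$.

\begin{lemma}\label{lem:contraction}
There is $\theta\in(0,1)$ with the following property for all small $r$. Let $x_s$ be an $n$-path of size $r$ from $x\in U$, let $J$ be its Jacobi field, and let $1\leq k\leq n$. Then on the flight $T^{-k}x_s$ we have
\begin{equation}\label{eqn:eta}
|J|\leq\eta,\qquad |J'|\leq\eta/\tau_0,
\end{equation}
with $\eta=r\theta^{\sigma_k(x)}$. At each endpoint $q$ of this flight,
\begin{equation}\label{eqn:ends}
\Big|\frac{dq}{ds}\Big|\leq\frac\eta{\cos\varphi},\qquad \Big|\frac d{ds}\cos^2\varphi\Big|\leq C\eta .
\end{equation}
If $\cos\varphi\geq\delta/2$ at its terminal point, then \eqref{eqn:eta} also holds with $\eta=r/(1+\kappa\delta(k-1)\tau_0)$.
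\end{lemma}

\begin{proof}
We have $|J|\leq r$ where $x_s$ crosses $H$, and hence at all earlier times back to the flight $T^{-n}x_s$. Suppose that $1\leq j<k$ and $T^{-j}x\in U$. As long as $T^{-j}x_s$ lies in $V$, its speed is at most $Cr$ by \eqref{eqn:slopes}. So for small $r$ it stays in $V$. On $V$ the function $\cos\varphi$ is bounded away from zero. By Lemma~\ref{lem:riccati}(b), $|J|$ grows along each of these flights by a fixed factor $1/\theta>1$. This proves the bound for $|J|$. The bound for the constant vector $J'=BJ$ follows from Lemma~\ref{lem:riccati}(a) at the terminal point. The inequalities \eqref{eqn:ends} follow from $|\Pi J|\leq|J|/\cos\varphi$ and from differentiating $\cos\varphi=|\ip v\nn|$. The last assertion is Lemma~\ref{lem:riccati}(b) with $c=\kappa\delta$.
\end{proof}

\section{Hopf's argument}

\noindent We compare past and future along the leaves. Since these are defined by finitely many iterates, no invariant manifolds are needed. Let $\Delta_n^\pm=|\det\partial_ph_n^\pm|$.

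\begin{lemma}\label{lem:distortion}
For almost every $x\in G^-(r)$ we have
\[
\sup_{n\geq1}\ \sup_{z\in W_n^-(x,r)}\frac{\Delta_n^-(z)}{\Delta_n^-(x)}<\infty .
\]
The same holds for $G^+(r)$, $W_n^+$ and $\Delta_n^+$.
\end{lemma}

The proof is postponed to the end of the section.

\begin{proposition}\label{prp:hopf}
Let $f$ be the indicator function of a set that is determined by the past and by the future, and fix $r,r'>0$. Then $f(x)=f(y)$ for almost every pair $(x,y)\in G^-(r)\times G^+(r')$ such that $W_n^-(x,r)$ meets $W_n^+(y,r')$ for all large $n$.
\end{proposition}

\begin{proof}
Fix $L>0$. Let $X_n$ be the set of pairs in $G^-(r)\times G^+(r')$ for which both suprema in Lemma~\ref{lem:distortion} are at most $L$ and the two $n$-th leaves meet. Let $z_n(x,y)$ be the point of intersection.

The pair $(x,y)$ is recovered from $(z,a(x),a(y))$, $z=z_n(x,y)$, by lifting the segments from $a(z)$ to $a(x)$ and to $a(y)$ into the level sets of $h_n^-$ and $h_n^+$. This defines a $C^1$-map on an open subset of $V\times\R^m\times\R^m$. It satisfies $h_n^-(x)=h_n^-(z)$ and $h_n^+(y)=h_n^+(z)$. Since $dh_n^\pm=\partial_ph_n^\pm\,(dp-\Gamma_n^\pm da)$, its Jacobian is
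\[
\frac{\Delta_n^-(z)}{\Delta_n^-(x)}\,\frac{\Delta_n^+(z)}{\Delta_n^+(y)}\,\det\big(\Gamma_n^-(z)-\Gamma_n^+(z)\big).
\]
By \eqref{eqn:slopes} and the area formula, every Borel function $g\geq0$ therefore satisfies
\[
\int_{X_n}g(z_n(x,y))\,dx\,dy\leq CL^2\int_Vg\,d\mu .
\]

Given $\epsilon>0$, choose functions $f^\pm$ with $\|f-f^\pm\|_{L^1}<\epsilon$ such that $f^\pm(x)$ depends only on the types of $T^{\pm k}x$, $0\leq k\leq n_0$. Types are locally constant and leaves are connected. So for $n\geq n_0$ we have on $X_n$
\[
|f(x)-f(y)|\leq|f-f^-|(x)+|f^--f^+|(z_n(x,y))+|f^+-f|(y).
\]
The integral of the right hand side is at most $C(1+L^2)\epsilon$. Hence $\int_{X_n}|f(x)-f(y)|\,dx\,dy\to0$. By Fatou's lemma $f(x)=f(y)$ for almost every pair that lies in $X_n$ for all large $n$. Now let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:distortion}]
Let $\tau_k$ be the length of $T^{-k}x$, and let $B_k$ be the value at its initial point of the solution that defines $\Gamma_n^-(x)$. Thus
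\begin{equation}\label{eqn:recursion}
B_n=0,\qquad B_k=R_k\,\Phi(B_{k+1},\tau_{k+1})\,R_k+\Theta_k\quad(1\leq k<n).
\end{equation}
Let $J$ be the Jacobi field of $(\dot a,\Gamma_n^-\dot a)$, and let $J_n$ be its constant value on $T^{-n}x$. The invariance of $\omega$ gives $\ip{\partial_ph_n^-\,\dot p}{J_n}=\ip{\dot p}{\dot a}$ for every $\dot p$. So $\Delta_n^-$ is the absolute determinant of $J_n\mapsto\dot a$. Up to a factor between $1/C$ and $C$, it equals
\begin{equation}\label{eqn:product}
\prod_{k=1}^{n-1}\det(I+\tau_kB_k).
\end{equation}

By the ergodic theorem, for almost every $x\in U$ we have $\liminf\sigma_k(x)/k>0$, while $\tau_k$ and the values of $1/\cos\varphi$ at the ends of $T^{-k}x$ are $O(k)$. Fix such an $x\in G^-(r)$. In the rest of the proof the positive constants $C$, $c$, $k_0$ may depend on $x$, but not on $n$ or on $z\in W_n^-(x,r)$. We mark the data of $z$ with a tilde.

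In Lemma~\ref{lem:contraction} we have $\eta\leq Ce^{-ck}$. For $k\geq k_0$, the second inequality in \eqref{eqn:ends} shows that $1/\cos\varphi\leq Ck$ along the whole $n$-path from $x$ to $z$. So the endpoints and directions of $T^{-k}x$ and $T^{-k}z$ are exponentially close. Since $S$ is H\"older continuous, \eqref{eqn:collision} gives, with a smaller $c$,
\[
|\tau_k-\tilde\tau_k|+\|R_k-\tilde R_k\|+\|\Theta_k-\tilde\Theta_k\|\leq Ce^{-ck}\qquad(k_0\leq k\leq n).
\]
For nonnegative $B,\tilde B$ and $t\geq\tau_0$ we have $\|\Phi\|\leq\tau_0^{-1}$, $\|\partial_t\Phi\|\leq\tau_0^{-2}$ and
\[
\|\Phi(B,t)-\Phi(\tilde B,t)\|=\|(I+tB)^{-1}(B-\tilde B)(I+t\tilde B)^{-1}\|\leq\|B-\tilde B\|.
\]
Hence \eqref{eqn:recursion} yields $\|B_k-\tilde B_k\|\leq\|B_{k+1}-\tilde B_{k+1}\|+Ce^{-ck}$. Summing, we get $\|B_k-\tilde B_k\|\leq Ce^{-ck}$ for $k\geq k_0$. The logarithms of the $k$-th factors in \eqref{eqn:product} for $x$ and $z$ therefore differ by at most
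\[
d\,\big(\tau_k\|B_k-\tilde B_k\|+|\tau_k-\tilde\tau_k|/\tau_0\big)\leq Cke^{-ck},
\]
which is summable.

For $k<k_0$ the factor for $x$ is at least $1$. The factor for $z$ is bounded, since $\|\tilde B_k\|\leq\tau_0^{-1}+\|\tilde\Theta_k\|$ and since, by the definition of $G^-(r)$, the point $z$ ranges in a compact subset of $\dom T^{-k}$.
\end{proof}

\section{The boundary area: Proof of Theorem~\ref{thm:rigid}}

\noindent We use the following two estimates from Lemma~\ref{lem:boundary} below. First,
\begin{equation}\label{eqn:O}
\mu(U\setminus G^\pm(r))\leq Cr .
\end{equation}
Second, if $Z\subseteq U$ is compact and all negative iterates are defined on $Z$, then
\begin{equation}\label{eqn:o}
\mu(Z^r\setminus G^-(r))=o(r)\qquad(r\to0).
\end{equation}

We also recall De Giorgi's structure theorem, see \cite[Theorem~3.59 and Proposition~2.85]{AFP}. Let $A$ have locally finite perimeter in an open subset of $\R^{2m}$, and let $\Hd$ be the $(2m-1)$-dimensional Hausdorff measure on its reduced boundary $\partial^*A$. Then $\Hd$ is the total variation of the derivative of the indicator function of $A$. At every $x\in\partial^*A$ the ratio $\Hd(B(x,\rho))/\rho^{2m-1}$ has a finite limit as $\rho\to0$, and $(A-x)/\rho$ converges locally in measure to a half-space $\{\ip{N_x}{\cdot}<0\}$ with $|N_x|=1$. For every $C^1$-hypersurface, $N_x$ is normal to it at $\Hd$-almost all of its points.

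\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $f$ be the indicator function of $A$. We show that $f$ is almost everywhere constant on $U$.

First we prove that $A$ has locally finite perimeter in $U$. Let $x\in G^-(r)$ and $y\in G^+(r)$ with $|x-y|\leq\lambda^2r/4$. For every $n$ both leaves are graphs over the ball of radius $r/2$ about $a(x)$. At its center they differ by at most $(1+\lambda^{-1})|x-y|<\lambda r$. So they meet, by Lemma~\ref{lem:meet}. For compact $U'\subseteq U$ and small $r$, Proposition~\ref{prp:hopf} and \eqref{eqn:O} give
\[
\int_{U'}|f(x+h)-f(x)|\,dx\leq\mu(U\setminus G^-(r))+\mu(U\setminus G^+(r))\leq Cr
\]
for almost every $h$ with $|h|\leq\lambda^2r/4$. By continuity this holds for every such $h$. Thus the difference quotients of $f$ are locally bounded in $L^1$, and the derivative of $f$ is a locally finite measure.

For $x\in\partial^*A$ let $b_x$ be a characteristic field of the hyperplane $N_x^\perp$. We claim that, at the point where $x$ crosses $H$,
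\begin{equation}\label{eqn:sign}
\ip{b_x}{b_x'}>0\qquad\text{for $\Hd$-almost every $x$.}
\end{equation}
Reversing time, the same proof gives the opposite strict inequality. Hence the claim implies $\Hd=0$, and then $f$ is almost everywhere constant on $U$.

On the set where some negative iterate is undefined, \eqref{eqn:sign} follows from Lemma~\ref{lem:tangent}(c). At the other points the limit $\Gamma(x)=\lim_n\Gamma_n^-(x)$ exists by \eqref{eqn:cauchy}. Its graph $E_x$ is a Lagrangian subspace on which $\ip J{J'}$ is positive definite. It suffices to show that $E_x\subseteq N_x^\perp$ for $\Hd$-almost all of these $x$, because then $b_x\in E_x$.

Suppose that this fails. Then there are $L>0$ and a compact set $Z\subseteq U\cap\partial^*A$ with $0<\Hd(Z)<\infty$, on which all negative iterates are defined, such that for every $x\in Z$ there is a vector
\[
e\in E_x\quad\text{with}\quad|e|\leq L,\quad\ip{N_x}e=-3 .
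\]
After shrinking $Z$ we can assume that $\Hd(Z\cap B(y,\rho))\leq C\rho^{2m-1}$ for all $y$ and all small $\rho$. By Fubini's theorem, every Borel set $Y$ then satisfies
\begin{equation}\label{eqn:fubini}
\int_Z\frac{\mu(Y\cap B(x,\rho))}{\mu(B(x,\rho))}\,d\Hd(x)\leq\frac C\rho\,\mu(Y\cap Z^\rho).
\end{equation}

Put $r=(L+2)\rho$. We apply \eqref{eqn:fubini} with radius $r$ to $Y=U\setminus G^-(r)$, and use \eqref{eqn:o}. We obtain a sequence $\rho\to0$ along which
\begin{equation}\label{eqn:dense-past}
\mu(B(x,r)\setminus G^-(r))=o(\rho^{2m})
\end{equation}
for $\Hd$-almost every $x\in Z$. Next we apply \eqref{eqn:fubini} with radius $\rho$ to $Y=U\setminus G^+(\epsilon\rho)$. By \eqref{eqn:O} the right hand side is at most $C\epsilon$. Fix $\epsilon\in(0,1/2)$ with $C\epsilon<\Hd(Z)/4$. By Fatou's lemma there are a point $x\in Z$ satisfying \eqref{eqn:dense-past} and a subsequence along which
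\begin{equation}\label{eqn:dense-future}
\mu(B(x,\rho)\setminus G^+(\epsilon\rho))\leq\tfrac14\,\mu(B(x,\rho)).
\end{equation}
We fix this $x$ and its vector $e$, and choose $\epsilon'\in(0,\epsilon)$ with $(L+2+\lambda^{-1})\epsilon'<2\lambda\epsilon$.

Let $\rho$ be a sufficiently small member of the subsequence. Since $A$ has density $1/2$ at $x$, \eqref{eqn:dense-future} shows that the points
\[
y\in\big(B(x,\rho)\cap G^+(\epsilon\rho)\big)\setminus A
\]
form a set of positive measure. For each of them the ball $B(y+\rho e,\epsilon'\rho)$ lies in $B(x,r)$ and in the half-space $\ip{N_x}{\cdot-x}<0$. By \eqref{eqn:dense-past} and the convergence of $(A-x)/\rho$, the points
\[
w\in B(y+\rho e,\epsilon'\rho)\cap G^-(r)\cap A
\]
also form a set of positive measure, for every such $y$.

By \eqref{eqn:cauchy} and the continuity of $\Gamma_N^-$ at $x$, there are $N$ and a neighborhood of $x$ in which $\|\Gamma_n^--\Gamma(x)\|\leq\epsilon'$ for all $n\geq N$, wherever $\Gamma_n^-$ is defined. As $\rho$ is small, this neighborhood contains the leaves $W_n^-(w,r)$. Such a leaf is the graph of a map $P^-$ whose domain contains the closed ball of radius $\epsilon\rho$ about $a(y)$. Since $e$ lies in the graph of $\Gamma(x)$ and $|w-y-\rho e|\leq\epsilon'\rho$, we get for $n\geq N$
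\[
|P^-(a(y))-p(y)|\leq(1+\lambda^{-1})\epsilon'\rho+\epsilon'(L+1)\rho<2\lambda\epsilon\rho .
\]
By Lemma~\ref{lem:meet}, $W_n^-(w,r)$ meets $W_n^+(y,\epsilon\rho)$ for all $n\geq N$. This holds for a set of pairs $(w,y)$ of positive measure, and on this set $f(w)=1$ and $f(y)=0$. This contradicts Proposition~\ref{prp:hopf}, and proves \eqref{eqn:sign}.
\end{proof}

\section{An estimate for the boundary terms}

\noindent Here we prove \eqref{eqn:O} and \eqref{eqn:o}. Each boundary term is measured at the tangency that causes it. In this way only the smooth manifold $\Tg$ enters, and none of its iterates.

\begin{lemma}\label{lem:boundary}
We have $\mu(U\setminus G^\pm(r))\leq Cr$ for all small $r$. If $Z\subseteq U$ is compact and all negative iterates are defined on $Z$, then $\mu(Z^r\setminus G^-(r))=o(r)$ as $r\to0$.
\end{lemma}

\begin{proof}
For a closed set $F\subseteq\Tg$ let $Y(F,\eta)$ be the set of flights for which there is $(q,v)\in F$ with the following properties: $q$ has distance at most $D$ from the flight and at most $\eta$ from its line, and $v$ differs from its direction by at most $\eta$. We claim that, for small $\eta$,
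\begin{equation}\label{eqn:Y}
\mu(Y(F,\eta))\leq C\eta\,\nu(F^\eta).
\end{equation}
A maximal $\eta$-separated subset of $F$ has at most $C\nu(F^\eta)\eta^{1-2m}$ elements. The lines within $2\eta$ of one element, in position and direction, have measure at most $C\eta^{2m}$. Since flights have length at least $\tau_0$, each line carries a bounded number of flights within distance $D+1$ of a given point. This proves \eqref{eqn:Y}.

Next, for every $j\geq0$ and every Borel set $Y\subseteq\M$ we have
\begin{equation}\label{eqn:returns}
\sum_{k\geq1}\mu\{x\in U\colon\sigma_k(x)=j,\ T^{-k}x\in Y\}\leq\mu(Y).
\end{equation}
Indeed, $x$ is the $(j+1)$-st point in $U$ on the strictly positive orbit of $T^{-k}x$. So the images of these sets under the maps $T^{-k}$ are disjoint subsets of $Y$.

Now let $x\in U\setminus G^-(r)$ have all its negative iterates defined. Let $k$ be minimal such that the closure of $\bigcup_{n\geq k}W_n^-(x,r)$ contains a point $z\notin\dom T^{-k}$. Write $z=\lim z_i$ with $z_i\in W_{n_i}^-(x,r)$ and $n_i\geq k$. By minimality $T^{-(k-1)}z$ is defined. Following the trajectory backward from the initial point of this flight, we first meet a scatterer tangentially. Let $(q,v)\in\Tg$ be this tangency, with $v$ pointing forward.

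We lift the trajectories to $\R^d$, continuously along the $n_i$-paths $x_s$ from $x$ to $z_i$. All the flights $T^{-k}x_s$ join the same two scatterers $K$ and $K'$. A subsequence of the flights $T^{-k}z_i$ converges to a segment from $K$ to $K'$. It has direction $v$ and contains $q$, since $q$ is the first contact seen from $K'$. Hence $q$ lies in the convex hull of $K\cup K'$, and has distance at most $D$ from each flight $T^{-k}x_s$. If \eqref{eqn:eta} holds along the paths, then $|J|\leq(1+D/\tau_0)\eta$ at the foot of the perpendicular from $q$ to the line of $T^{-k}x_s$. This bounds the rate at which the distance from $q$ to the line changes. The direction changes at rate $|J'|$. Integrating in $s$ and letting $i\to\infty$, we find
\begin{equation}\label{eqn:near}
T^{-k}x\in Y(\{(q,v)\},C\eta).
\end{equation}
By Lemma~\ref{lem:contraction} we can take $\eta=r\theta^{\sigma_k(x)}$. Then \eqref{eqn:returns} and \eqref{eqn:Y} give
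\[
\mu(U\setminus G^-(r))\leq\sum_{j\geq0}\mu(Y(\Tg,Cr\theta^j))\leq Cr .
\]
The estimate for $G^+(r)$ follows by reversing time.

For the second assertion we apply the same argument to the tail. Let $F_\delta\subseteq\Tg$ be the closure of the set of those $(q,v)$ whose forward ray meets the next scatterer with $\cos\varphi\leq\delta$. An element of $\bigcap_{\delta>0}F_\delta$ is a limit of such rays with $\cos\varphi\to0$. If their free paths stay bounded, its ray is tangent to a second scatterer. Otherwise its ray misses the interiors of all scatterers. By Lemma~\ref{lem:tangent}(b) we conclude that $\nu(F_\delta)\to0$ as $\delta\to0$.

Fix $\delta>0$ and $N\geq1$, and suppose in addition that $x\in Z^r$. The point $z$ lies within $Cr$ of the compact subset $Z$ of the open set $\dom T^{-N}$. So $k>N$ if $r$ is small. If $(q,v)\in F_\delta$, then \eqref{eqn:near} gives $T^{-k}x\in Y(F_\delta,Cr\theta^{\sigma_k(x)})$. If $(q,v)\notin F_\delta$, then $\cos\varphi>\delta$ at the terminal point of $T^{-k}z_i$ for large $i$. For small $r$, \eqref{eqn:ends} shows that $\cos\varphi\geq\delta/2$ there along the whole path. By the last part of Lemma~\ref{lem:contraction}, \eqref{eqn:near} then holds with
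\[
\eta=r\min\{\theta^{\sigma_k(x)},\beta\},\qquad\beta=\frac1{1+\kappa\delta N\tau_0}.
\]
Using \eqref{eqn:returns} and \eqref{eqn:Y} in both cases, we obtain
\[
\limsup_{r\to0}\frac{\mu(Z^r\setminus G^-(r))}r\leq C\nu(F_\delta)+C\sum_{j\geq0}\min\{\theta^j,\beta\}.
\]
The constants do not depend on $\delta$ or $N$. We let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\section{From local to global: Proof of Theorem~\ref{thm:K}}

\noindent We use the theorem of Rokhlin and Sinai \cite{RS} in the following form. Let $\xi$ be a countable generating partition of finite entropy for an automorphism $T$ of a Lebesgue probability space. Then the two tail $\sigma$-algebras $\bigcap_n\bigvee_{k\geq n}T^{\pm k}\xi$ coincide up to null sets with the Pinsker algebra of $T$. This algebra is $T$-invariant, and it is trivial if and only if $T$ is a $K$-automorphism.

\begin{lemma}\label{lem:generator}
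The partition of $\M$ by types has finite entropy and is generating.
\end{lemma}

\begin{proof}
Flights of length at most $t$ have $O(t^d)$ types, and $\tau$ is integrable. So the entropy is finite.

It remains to show that a complete trajectory is determined by its types. Consider two trajectories in $\R^d$ whose collision points $q_k$ and $\tilde q_k$, $k\in\mathbb Z$, lie on the same scatterers. Let $v_k$ and $\tilde v_k$ be the outgoing directions, and put $u_k=\tilde q_k-q_k$, $w_k=\tilde v_k-v_k$. Then
\begin{align*}
\ip{u_{k+1}-u_k}{w_k}&=\tfrac12\big(|q_{k+1}-q_k|+|\tilde q_{k+1}-\tilde q_k|\big)|w_k|^2\geq\tau_0|w_k|^2,\\
\ip{u_k}{w_k-w_{k-1}}&=2\cos\tilde\varphi_k\ip{u_k}{\nn(\tilde q_k)}-2\cos\varphi_k\ip{u_k}{\nn(q_k)}\geq0 .
\end{align*}
By strict convexity the second inequality is strict unless $u_k=0$. The sequence $\ip{u_k}{w_k}$ is therefore non-decreasing, and it is bounded by $2D$. Hence $\sum|w_k|^2<\infty$, and the sequence tends to zero at both ends. So it vanishes, and $u_k=0$ for all $k$.
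\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Let $f$ be the indicator function of a set in the Pinsker algebra, and put $f_j=f\circ T^j$ for $j\in\mathbb Z$. By Lemma~\ref{lem:generator} and Theorem~\ref{thm:rigid}, every $f_j$ is locally constant on $\M$ after a change on a null set.

Fix a scatterer $K$. We view $f_j$ as a function on the connected manifold
\[
\M_K=\{(q,v)\colon q\in\partial K,\ |v|=1,\ \ip v{\nn(q)}>0\},
\]
where it is defined almost everywhere. It is constant near $(q,v)$ if the outgoing ray determines a flight. Since $f_j\circ T=f_{j+1}$, it is also almost everywhere constant near $(q,v)$ if the incoming ray determines a flight. The remaining points form a closed set. Each of them lies on two hypersurfaces as in Lemma~\ref{lem:tangent}(a), given by an earlier and by a later tangency. Just after the collision at $q$ their characteristic fields satisfy $\ip b{b'}>0$ and $\ip b{b'}<0$, respectively. So the hypersurfaces are transverse. Thus the closed set has $(2m-1)$-dimensional Hausdorff measure zero, and does not disconnect $\M_K$. It follows that $f_j$ is almost everywhere equal to a constant $c_j(K)$ on $\M_K$.

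Call two scatterers adjacent if a flight joins them. This relation is symmetric, and for adjacent $K$ and $K'$ we have
\begin{equation}\label{eqn:adjacent}
c_{j+1}(K)=c_j(K').
\end{equation}
Choose a line tangent to $K$ as in Lemma~\ref{lem:tangent}(b). Let $K'$ and $K''$ be the first scatterers that it meets on the two sides of the tangency. Translating the line slightly into $K$ and slightly away from $K$, we see that $K$, $K'$ and $K''$ are pairwise adjacent. Now \eqref{eqn:adjacent} gives $c_{j+2}(K)=c_j(K)$ and $c_{j+3}(K)=c_j(K)$. Hence $c(K)=c_j(K)$ does not depend on $j$, and adjacent scatterers have the same value.

Suppose that $c$ is not constant. Since $c$ is $\Lambda$-invariant, there is a shortest segment joining two scatterers with different values. It is normal to both, and by minimality it meets no third scatterer. So it is a flight, which is a contradiction. Thus $f$ is almost everywhere constant, and $T$ is a $K$-automorphism. Up to a null set the billiard flow is the suspension of $T$ under the integrable function $\tau$, and so it is ergodic.
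\end{proof}

\end{document}
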